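\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage[margin=1.25in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{tikz-cd}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newenvironment{restate}[2]{\par\medskip\noindent\textbf{#1~\ref{#2}.}\itshape}{\par\medskip}

\DeclareMathOperator\Diff{Diff}
\DeclareMathOperator\Homeo{Homeo}
\DeclareMathOperator\Sep{Sep}
\DeclareMathOperator\Con{Con}
\DeclareMathOperator\Fr{Fr}
\DeclareMathOperator\BSO{BSO}
\DeclareMathOperator*\colim{colim}
\DeclareMathOperator*\hocolim{hocolim}
\newcommand{\BDiff}{B\!\Diff}
\newcommand{\BHomeo}{B\!\Homeo}
\newcommand{\hq}{/\!\!/}
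\newcommand{\bt}{\bullet}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}

\title[Extending families of diffeomorphisms]{Extending families of diffeomorphisms over 4-dimensional handlebodies, and Hatcher's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the restriction map $\BDiff(H_g)\to\BDiff(U_g)$, from the 4-dimensional handlebody of genus $g$ to its boundary, has a section for every $g$. The same holds for any compact 3-manifold and its 4-dimensional compression body. We use these sections to prove Hatcher's conjecture that the stable homology of $\BDiff^+(U_g)$ is the homology of $Q_0(\BSO(4)_+)$.
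\end{abstract}
\maketitle

\section*{Introduction}

Write $H_g=(S^1\times D^3)^{\natural g}$ and $U_g=\partial H_g=(S^1\times S^2)^{\#g}$. More generally, cut a compact 3-manifold $M$ along spheres into irreducible pieces, and let $P$ be the union of the pieces other than $S^3$. Reversing this process gives a \emph{compression body} $W(M)$. It is obtained from $P\times[0,1]$ by attaching $0$- and $1$-handles on the side of $P\times\{1\}$, and its top face is $M$. For example $W(U_g)=H_g$. Let $\Diff(W(M),M)$ be the group of diffeomorphisms preserving the top face.

\begin{restate}{Theorem}{thm:section}
For every compact 3-manifold $M$ the restriction map $\BDiff(W(M),M)\to\BDiff(M)$ has a section $s$. In particular, $\BDiff(H_g)\to\BDiff(U_g)$ has a section for all $g\ge0$.
\end{restate}

The manifold $M$ need not be closed or orientable, and the sections are coherently compatible with marked discs and connected sums (Theorem~\ref{thm:natural}).

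Laudenbach and Po\'enaru \cite{LP} showed that an individual diffeomorphism of $U_g$ extends over $H_g$. Boyd, Bregman and Steinebrunner \cite{BBS25} constructed a section of $\BHomeo(H_g)\to\BHomeo(U_g)$, and observed that a smooth section would be better suited to applications. Their proof rests on the Alexander trick in dimension 4. We replace that trick with M\"obius geometry, and the resulting section lifts theirs (Remark~\ref{rem:top}). It has the following consequences.

\begin{restate}{Corollary}{cor:section}
The map $\Diff(H_g)\to\Diff(U_g)$ has a continuous section, and
\[\pi_0\Diff(H_g)\cong\pi_0\Diff_\partial(H_g)\rtimes\pi_0\Diff(U_g).\]
If $U_g$ is a boundary component of a compact smooth 4-manifold $X$, then the restriction map $\BDiff(X\cup_{U_g}H_g,H_g)\to\BDiff(X,U_g)$ has a section.
\end{restate}

The continuous section cannot in general be a homomorphism: Ghys \cite{Ghys} ruled this out for $g=0$.

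One motivation for \cite{BBS25} was a description of the stable homology of $\BDiff(U_g)$ proposed by Hatcher in a 2012 lecture and recorded there as a conjecture. Put $Q=\Omega^\infty\Sigma^\infty$. For a bundle of oriented 4-manifolds, the Becker--Gottlieb transfer followed by the classifying map of the vertical tangent bundle gives a map $\tau$ from the base to $Q(\BSO(4)_+)$. For a monomial $c\in H^*(\BSO(4);\bbQ)=\bbQ[p_1,e]$, let $\alpha_c$ be the transfer of the class $c$ of the vertical tangent bundle. The classes $s^*\alpha_c$ were suggested in \cite{BBS25} as generators of the stable cohomology. We prove the conjecture integrally, with these generators.

\begin{restate}{Theorem}{thm:hatcher}
For each $i$ and all sufficiently large $g$, the map
\[\tau\circ s\colon\BDiff^+(U_g)\longrightarrow Q_{1-g}(\BSO(4)_+)\]
is an isomorphism on integral homology in degrees $\le i$. The same holds for diffeomorphisms fixing any number of disjoint discs. In particular
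\[H_*(\colim_g\BDiff_{D^3}(U_g);\Z)\cong H_*(Q_0(\BSO(4)_+);\Z),\]
and the stable rational cohomology ring is $\bbQ[\,s^*\alpha_c\mid c\ne1\text{ a monomial in }p_1,e\,]$.
\end{restate}

Since $\Diff(U_g)\simeq\Homeo(U_g)$ \cite{Cerf,Hatcher83}, the theorem also holds for homeomorphisms. We do not determine the optimal stable range.

Several ideas below have earlier sources. Resolving $\BDiff(M)$ by separating systems is the method of \cite{BBS24,BBS25,BBS26}. Budney \cite{Budney} used conformal balls to make the framed discs operad cyclic. Giansiracusa \cite{Gian} described moduli spaces of 3-dimensional handlebodies as a modular envelope, and an analogue for 3-manifolds by Barkan and Steinebrunner is announced in \cite{BBS26}. Theorem~\ref{thm:hatcher} is a relative of Galatius's theorem on $\mathrm{Aut}(F_g)$ \cite{Galatius} and of results on high-dimensional handlebodies \cite{BP}. Our proof borrows from Madsen and Weiss \cite{MW} their category of surgeries and their way of making manifolds connected. Homological stability for 3-manifolds was studied by Hatcher and Wahl \cite{HW} for mapping class groups and by Lam \cite{Lam} for diffeomorphism groups. We prove the version we need, using a polynomiality argument in the spirit of \cite{CEF}.

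\subsection*{Outline of paper}
Section~\ref{sec:prelim} introduces marked manifolds, and Section~\ref{sec:sep} treats separating systems. The section $s$ is constructed in Section~\ref{sec:section}. Section~\ref{sec:stab} proves homological stability, Section~\ref{sec:surgery} computes the stable homology, and Section~\ref{sec:hatcher} identifies the resulting isomorphism with the transfer.

\section{Preliminaries on marked manifolds}\label{sec:prelim}

Manifolds are smooth and compact, but possibly disconnected. A 4-manifold $X$ may have corners, and comes with a chosen face $\partial_+X$ of its boundary. An \emph{equivalence} is a weak homotopy equivalence, and sections of maps between classifying spaces are understood up to homotopy. Realisations of simplicial spaces are fat realisations.

A \emph{family} over $\Delta^k$ is a bundle of manifolds, with any additional structure varying continuously in the $C^\infty$ topology. The \emph{moduli space} of manifolds with a given type of structure is the realisation of the simplicial space whose $k$th term is the nerve of the groupoid of families over $\Delta^k$. If $Z(M)$ is the space of structures on $M$, the moduli space is $\coprod_{[M]}Z(M)\hq\Diff(M)$. The constructions below are functorial up to canonical isomorphism. They therefore give pseudofunctors to groupoids, and hence diagrams in the $\infty$-category of spaces. We describe them on single manifolds; by isotopy extension they apply equally to families.

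Let $\rho=\mathrm{diag}(1,1,-1,-1)$ and put
\[J=\{x\in D^4\mid x_4\ge-\tfrac12\},\qquad A=J\cap\rho J,\qquad J^3=J\cap S^3,\qquad A^3=A\cap S^3.\]
Thus $J^3$ is a 3-disc, and $A^3\cong S^2\times[0,1]$.

\begin{defn}
A \emph{mark} on a 3-manifold is an embedding of $J^3$ in its interior, and a \emph{neck} is an embedding of $A^3$ in its interior. A \emph{mark} on a 4-manifold $X$ is an embedding $e\colon J\to X$ with $e^{-1}(\partial X)=J^3$ which restricts to a mark on $\partial_+X$. For a finite set $L$, an \emph{$L$-marked manifold} is a manifold with disjoint marks $e_a$, $a\in L$. We write $\cM(L)$ and $\cH(L)$ for the moduli spaces of $L$-marked 3-manifolds and 4-manifolds.
\end{defn}

To \emph{glue} an ordered pair of marks $(a,b)$, delete the images of $\{x_4\ge\frac12\}$ under $e_a$ and $e_b$, and identify $e_a(x)$ with $e_b(\rho x)$ for $|x_4|<\frac12$. The result has a canonical smooth structure. In dimension 4 this attaches a 1-handle. In dimension 3 it is a $0$-surgery, and creates a neck. The inverse operation, \emph{cutting}, turns a 3-manifold with a neck into one with an ordered pair of marks. A manifold with a collection of pairs of marks has a \emph{dual graph}, with a vertex for each component and an edge for each pair.

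Let $\cL$ be the category of finite sets in which a morphism $L\to L'$ is an injection $L'\hookrightarrow L$ together with a set of disjoint ordered pairs in the complement of its image. Such a morphism acts by gluing these pairs and forgetting the remaining marks outside $L'$. This makes $\cH$ and $\cM$ into $\cL$-diagrams, with a natural transformation $\partial_+\colon\cH\to\cM$.

There is an oriented variant of everything, in which marks and necks preserve orientation. Gluing respects it because $\det\rho=1$. All arguments in the next two sections apply to both variants.

\section{Separating systems}\label{sec:sep}

A \emph{separating system} in a 3-manifold $M$ is a finite set $\Sigma$ of disjoint necks such that cutting along $\Sigma$ gives a manifold with irreducible components. Unlike \cite{BBS24}, we parametrise the spheres and allow them to bound balls. Separating systems exist by Kneser's theorem \cite[Chapter 3]{Hempel}. Cutting an irreducible manifold $P$ along a neck gives $P\sqcup S^3$, and gluing $P$ to $S^3$ gives $P$. Induction on the number of necks yields two facts.
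\begin{itemize}
\item[(S1)] A set of disjoint necks containing a separating system is a separating system.
\item[(S2)] A subset $\Sigma'$ of a separating system $\Sigma$ is separating if and only if $\Sigma\setminus\Sigma'$ is a forest in the dual graph of $\Sigma$, each tree of which has at most one vertex that is not a 3-sphere.
\end{itemize}

Let $C\subset M$ be a finite disjoint union of marks and necks. Write $\Sep(M,C)$ for the set of separating systems of $M$ disjoint from $C$. For non-empty oriented $M$, write $\Con(M,C)$ for the set of finite collections of ordered pairs of marks, disjoint from each other and from $C$, whose gluing gives a connected manifold. Both are topological posets under inclusion, and we write $N_\bt$ for their nerves.

The following is a variant of \cite[Proposition 3.12]{BBS24}. We give a proof, since our conventions and hypotheses differ.

\begin{prop}\label{prop:contractible}
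The spaces $|N_\bt\Sep(M,C)|$ and $|N_\bt\Con(M,C)|$ are weakly contractible.
\end{prop}
\begin{proof}
We may assume $M\ne\emptyset$. Let $\Pi$ be either poset. The \emph{core} of an element of $\Pi$ is the union of the unparametrised spheres $\{x_4=0\}$ in its necks, or the set of pairs of centres of its marks. Let $K(C)$ be the abstract simplicial complex whose vertices are the cores of non-empty elements, and whose simplices are the finite sets of pairwise disjoint vertices.

We first show that $K(C)$ is contractible. For $\Con$, any finite set of vertices has a common neighbour, which suffices. For $\Sep$, let $K_0$ be a finite subcomplex. Choose a vertex $Z$ of $K(C)$ transverse to all vertices of $K_0$. (A vertex exists: extend the necks of $C$ to a separating system avoiding the marks, and take a parallel copy.) Consider all discs in $Z$ bounded by a circle of $Z\cap v$ for some vertex $v$ of $K_0$. If there are any, choose one, $D$, that is minimal under inclusion, and let $S\subset v$ be the sphere containing $\partial D$. By minimality the interior of $D$ misses $v$, and $D$ misses all neighbours of $v$ in $K_0$.

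Surgery on a push-off of $S$ along $D$ gives spheres $S',S''$ which cobound a thrice-punctured 3-sphere with $S$. By (S1) and (S2), $(v\setminus S)\cup S'\cup S''$ is separating. A parallel copy $v'$ of it is disjoint from $v$ and from the neighbours of $v$ in $K_0$, and meets $Z$ in fewer circles than $v$ does. Replacing $v$ by $v'$ changes the inclusion of $K_0$ by a homotopy. After finitely many steps all vertices miss $Z$, and $K_0$ has been moved into the star of $Z$. Hence $K(C)$ is contractible.

For a simplex $\xi$ of $K(C)$, let $\Pi^\xi\subset\Pi$ be the open subposet of elements disjoint from $\xi$. It is the increasing union of the open subposets of elements missing smaller and smaller closed neighbourhoods $V$ of $\xi$. Each $V$ contains an element $\Lambda\in\Pi^\xi$, obtained by pushing off and thickening a vertex of $\xi$. The zigzag $\Sigma\subseteq\Sigma\cup\Lambda\supseteq\Lambda$ contracts the corresponding subposet inside $\Pi^\xi$. Thus $|N_\bt\Pi^\xi|\simeq*$.

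Given a chain $\Sigma_0\subseteq\dots\subseteq\Sigma_p$, the simplices $\xi$ for which it lies in $N_p\Pi^\xi$ form the contractible complex $K(C\cup\Sigma_p)$. If a space is covered by a poset-indexed diagram of open sets, and the indices of the sets containing any given point form a contractible poset, then the space is the homotopy colimit of the diagram \cite[Theorem A.3.1]{HA}. So $N_p\Pi\simeq\hocolim_\xi N_p\Pi^\xi$ for each $p$, and
\[|N_\bt\Pi|\simeq\hocolim_\xi|N_\bt\Pi^\xi|\simeq|K(C)|\simeq*.\qedhere\]
\end{proof}

\section{Construction of the section}\label{sec:section}

Let $G$ be the group of M\"obius transformations of $D^4$. It contains $O(4)$ as a deformation retract. The dilations $\delta_u\in G$, $0<u\le1$, towards the pole $(0,0,0,1)$ map $J$ into itself and shrink it to the pole as $u\to0$.

\begin{defn}
A \emph{block} is a 4-manifold of one of the following two kinds.
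\begin{enumerate}
\item A \emph{M\"obius ball} is a manifold $X$ with a $G$-orbit of diffeomorphisms $D^4\to X$, and $\partial_+X=\partial X$. Its marks are required to be restrictions of these diffeomorphisms.
\item A \emph{product block} is a manifold $X$ with an identification $X\cong\partial_+X\times[0,1]$ extending $\partial_+X=\partial_+X\times\{1\}$, where $\partial_+X$ is connected, irreducible and not $S^3$. Its marks are arbitrary.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:blocks}
Taking $\partial_+$ gives an equivalence from the moduli space of $L$-marked disjoint unions of blocks to the moduli space of $L$-marked 3-manifolds with irreducible components.
\end{lem}
\begin{proof}
It suffices to treat a single block. The automorphism group of the product block $P\times[0,1]$ is $\Diff(P)$. That of a M\"obius ball is $G$, and $G\to\Diff(S^3)$ is an equivalence by Hatcher's theorem \cite{Hatcher83}. It remains to compare the spaces of markings. Taking 1-jets along $S^3$ at the pole identifies the markings of a 3-manifold, and those of a product block, with framed configurations up to equivalence, by the usual shrinking argument. For a M\"obius ball, precomposition with $\delta_u$ shows that the space of markings is equivalent to the space of tuples in $G^L$ sending the pole to distinct points. The stabiliser of the pole deformation retracts to $O(3)$, so we again obtain framed configurations.
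\end{proof}

The reason for using blocks is that they absorb M\"obius balls without any choices.

\begin{lem}\label{lem:absorb}
Suppose that blocks are glued according to a tree which contains at most one product block. The result is canonically a block, and the remaining marks are marks on this block. The block structure is unchanged if the gluing is performed in stages.
\end{lem}
\begin{proof}
Let $e_a$ be a mark on a block $X$. Let $e_b$ be a mark on a M\"obius ball $Y$, and let $\bar e_b\colon D^4\to Y$ be its unique M\"obius extension. The part of $Y$ that survives the gluing is $\bar e_b(\{x_4<\frac12\})$. The map $e_a\rho\bar e_b^{-1}$ on this part, together with the inclusion of the surviving part of $X$, is a diffeomorphism from the glued manifold to $X$. Use it to transport the block structure.

For a tree, take the product block as root, or any vertex if there is none. We get a diffeomorphism to the root block, given on each piece by composing the maps $e_a\rho\bar e_b^{-1}$ along the path to the root. If all blocks are M\"obius balls, these maps are M\"obius. The resulting structure is then the unique one agreeing with the given structures on the pieces, so it does not depend on the root. To glue in stages, root each subtree at its vertex nearest to the chosen root. This yields the same composites.
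\end{proof}

\begin{thm}\label{thm:natural}
The map of $\cL$-diagrams $\partial_+\colon\cH\to\cM$ has a section $s$, which takes the component of $M$ to the component of $W(M)$. The same holds for oriented manifolds.
\end{thm}
\begin{proof}
Let $\cD_p(L)$ be the moduli space of $L$-marked 3-manifolds with a chain $\Sigma_0\subseteq\dots\subseteq\Sigma_p$ of separating systems disjoint from the marks. It is simplicial in $p$. It is also functorial in $L$, if the neck created by a gluing is added to every $\Sigma_j$. By Proposition~\ref{prop:contractible}, $|\cD_\bt(L)|\to\cM(L)$ is an equivalence.

Let $\cS_p(L)$ be the moduli space of the following data:
\begin{itemize}
\item finite sets $T_0\subseteq\dots\subseteq T_p$;
\item a disjoint union of blocks marked by $L\sqcup(T_p\times\{\pm\})$, such that $T_p\setminus T_0$ is a forest in the dual graph with at most one product block in each tree.
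\end{itemize}
A simplicial operator $\theta\colon[q]\to[p]$ glues the pairs in $T_p\setminus T_{\theta(q)}$ and retains the chain $T_{\theta(0)}\subseteq\dots\subseteq T_{\theta(q)}$. By Lemma~\ref{lem:absorb} this defines a simplicial object. A morphism of $\cL$ acts by forgetting the specified marks and adding the specified pairs to every $T_j$.

Gluing all pairs in $T_p$ gives an augmentation $\cS_\bt(L)\to\cH(L)$. Taking $\partial_+$ of the glued manifold and recording the necks gives a map $\cS_\bt(L)\to\cD_\bt(L)$. We obtain a commutative square of $\cL$-diagrams
\[\begin{tikzcd}
{|\cS_\bt|}\ar[r]\ar[d]&\cH\ar[d,"\partial_+"]\\
{|\cD_\bt|}\ar[r,"\simeq"]&\cM.
\end{tikzcd}\]
By cutting along $\Sigma_p$ and applying (S2), we see that $\cD_p(L)$ has the same description as $\cS_p(L)$, with irreducible 3-manifolds in place of blocks. So the left map is an equivalence by Lemma~\ref{lem:blocks}. Define $s$ as the composite $\cM\simeq|\cS_\bt|\to\cH$. On the component of $M$ it yields the manifold obtained by gluing blocks according to a separating system of $M$, which is $W(M)$.
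\end{proof}

Taking $L=\emptyset$ gives the main theorem.

\begin{thm}\label{thm:section}
For every compact 3-manifold $M$ the restriction map $\BDiff(W(M),M)\to\BDiff(M)$ has a section $s$. In particular, $\BDiff(H_g)\to\BDiff(U_g)$ has a section for all $g\ge0$.\qed
\end{thm}

\begin{cor}\label{cor:section}
The map $\Diff(H_g)\to\Diff(U_g)$ has a continuous section, and
\[\pi_0\Diff(H_g)\cong\pi_0\Diff_\partial(H_g)\rtimes\pi_0\Diff(U_g).\]
If $U_g$ is a boundary component of a compact smooth 4-manifold $X$, then the restriction map $\BDiff(X\cup_{U_g}H_g,H_g)\to\BDiff(X,U_g)$ has a section.
\end{cor}
\begin{proof}
These diffeomorphism groups have the homotopy type of CW complexes, so looping $s$ gives a right homotopy inverse to restriction. Restriction is a fibre bundle over a metrisable base, hence a Hurewicz fibration, and so it has a continuous section. The semidirect product comes from the long exact sequence of $\BDiff(H_g)\to\BDiff(U_g)$, which $s$ splits. For the last claim, apply $s$ to the $U_g$-bundle in the boundary of the universal $X$-bundle, and attach the resulting $H_g$-bundle using fibrewise collars.
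\end{proof}

\begin{rem}\label{rem:top}
The section $s$ lifts the section of \cite{BBS25}. For $g=0$ this follows from the Alexander trick. For $g\ge1$, a point of $\cS_p(\emptyset)$ over $U_g$ gives a handlebody containing the 3-discs $\{x_4=0\}\subset A$. Discarding the discs whose boundaries bound balls leaves a chain of disc systems in the sense of \cite{BBS25}. So the map from this component of $|\cS_\bt(\emptyset)|$ to $\BHomeo(H_g)$ factors through their moduli space of handlebodies with disc systems. Their section is defined by inverting the map from that space to $\BHomeo(U_g)$, so the two sections agree.
\end{rem}

\section{Homological stability}\label{sec:stab}

From now on all manifolds are oriented. Let $\cU(L)\subset\cM(L)$ consist of the manifolds whose components are each diffeomorphic to some $U_g$, where $U_0=S^3$. This class is closed under gluing, and also under cutting, by uniqueness of prime decompositions. Let $\cU_{g,n}$ be the connected moduli space of $U_g$ with $n$ marks. It classifies oriented $U_g$-bundles with $n$ trivialised discs. Forgetting a mark and gluing a pair give maps
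\[\phi\colon\cU_{g,n+1}\to\cU_{g,n},\qquad\gamma\colon\cU_{g,n+2}\to\cU_{g+1,n}.\]
We can also \emph{attach} a fixed point of $\cU_{h,m+1}$, by gluing one of its marks to a chosen mark. This gives a map $\cU_{g,n}\to\cU_{g+h,n+m-1}$, whose homotopy class is independent of the fixed point. For $(h,m)=(0,1)$ the map is homotopic to the identity, since by Lemma~\ref{lem:absorb} it can be taken to shrink the mark. For $(h,m)=(0,2)$ we call it $\beta$ and say that it \emph{splits} the mark. Thus $\phi\beta\simeq\mathrm{id}$.

\begin{lem}\label{lem:nonsep}
Fix $n$ marks on $U_g$. Let $Y_q$ be the space of ordered $(q+1)$-tuples of disjoint necks which avoid the marks and have connected complement. The realisation of the semi-simplicial space $Y_\bt$ is $(g-2)$-connected.
\end{lem}
\begin{proof}
Let $Y_{q,p}$ consist of a point of $Y_q$ and a chain $\Sigma_0\subseteq\dots\subseteq\Sigma_p$ of separating systems avoiding the marks, such that $\Sigma_0$ contains the given necks. The map $Y_{q,p}\to Y_q$ is a fibre bundle, whose fibre is $N_p\Sep$ of the cut manifold. Hence $|Y_{\bt,\bt}|\simeq|Y_\bt|$ by Proposition~\ref{prop:contractible}.

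The map $Y_{q,p}\to N_p\Sep$ is a finite covering. Its fibre is the set of ordered $(q+1)$-tuples of distinct edges of the dual graph of $\Sigma_0$ whose removal leaves the graph connected. Such sets of edges are the independent sets of a matroid of rank $g$, the cographic matroid. They form a shellable complex of dimension $g-1$ \cite{Bjorner}. The ordered simplices of a Cohen--Macaulay complex of dimension $g-1$ form a $(g-2)$-connected semi-simplicial set \cite[Proposition 2.14]{RWW}. Thus $|Y_{\bt,\bt}|\to|N_\bt\Sep|\simeq*$ is $(g-1)$-connected.
\end{proof}

\begin{lem}\label{lem:poly}
Let $n\ge2$ and $k>i$. Label the marks of $\cU_{g,n+2k}$ so that they include $a,b$ and pairs $(a_1,b_1),\dots,(a_k,b_k)$. Let $\epsilon_j$ be the self-map which forgets $a_j,b_j$ and then recreates them by splitting $a$ and $b$ respectively. With field coefficients, the images of the $(\epsilon_j)_*$ span $H_i(\cU_{g,n+2k})$.
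\end{lem}
\begin{proof}
Let $N\subset U_g$ be the complement of the first $n$ marks, and let $\Gamma$ be the group of diffeomorphisms fixing slightly larger discs pointwise. Then $\cU_{g,n+2k}\simeq Z\hq\Gamma$, where $Z\subset\Fr(N)^{2k}$ is the space of positively framed configurations. We represent $\epsilon_j$ by a $\Gamma$-equivariant self-map of $\Fr(N)^{2k}$ preserving $Z$. This map pushes all points away from $a$ and $b$ using collars, and puts the $j$th pair at fixed framed points in the vacated regions.

By Totaro's theorem \cite[Theorem 1]{Totaro} and the parallelisability of $N$, the $E_2$-page of the Leray spectral sequence of $Z\hookrightarrow\Fr(N)^{2k}$ is generated as an algebra by two kinds of classes. These are the positive-degree classes pulled back from a single factor, and classes of total degree $2$ supported on the diagonal of two factors. The map $\epsilon_j^*$ kills the generators involving the $j$th pair and fixes the others. A monomial of total degree at most $i$ involves at most $i$ factors, so it misses some pair. Hence the operator $\Theta=\prod_j(1-\epsilon_j)$ vanishes on $E_2$ in these degrees.

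It follows that $\Theta$ is nilpotent on $H_{\le i}(Z)$. By the Serre spectral sequence it is nilpotent on $H_i(Z\hq\Gamma)$. So $1-\Theta$ is surjective on this group, and its image lies in the sum of the images of the $(\epsilon_j)_*$.
\end{proof}

\begin{prop}\label{prop:stab}
For every $i$ there is $g(i)$ such that $\phi\colon\cU_{g,n+1}\to\cU_{g,n}$ and $\gamma\colon\cU_{g,n+2}\to\cU_{g+1,n}$ are isomorphisms on $H_{\le i}(-;\Z)$ for all $g\ge g(i)$ and $n\ge0$.
\end{prop}
\begin{proof}
It suffices to prove this with field coefficients and a bound independent of the field. We induct on $i$, the case $i=0$ being clear. Throughout, $g$ is large in terms of $i$ alone.

\emph{Step 1: $\gamma$ is surjective.} Taking homotopy orbits in Lemma~\ref{lem:nonsep} gives an augmented spectral sequence
\[E^1_{q,j}=H_j(\cU_{g-q-1,\,n+2q+2}),\qquad q\ge-1,\]
converging to zero for $q+j\le g-2$. All face maps are gluing maps. For $j<i$ and $q\le i+2$ they are isomorphisms by induction. They commute with the augmentation, so in this range $d^1$ is alternately an isomorphism and zero. Hence $E^2_{-1,i}=E^2_{0,i}=0$, which means that
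\begin{equation}\label{eq:coeq}
H_i(\cU_{g-2,n+4})\xrightarrow{d_0-d_1}H_i(\cU_{g-1,n+2})\xrightarrow{\gamma}H_i(\cU_{g,n})\longrightarrow0
\end{equation}
is exact.

\emph{Step 2: $\phi$ is bijective for $n\ge1$.} It is enough to show that the map $\beta\colon\cU_{g,n}\to\cU_{g,n+1}$, splitting a mark into $a$ and $b$, is surjective on $H_i$. Put $k=i+1$. By Step 1, $\gamma^k\colon\cU_{g-k,n+1+2k}\to\cU_{g,n+1}$ is surjective on $H_i$. By Lemma~\ref{lem:poly} it now suffices to factor each $\gamma^k\epsilon_j$ through $\beta$. This composite forgets the $j$th pair, glues the other pairs, and then glues $a$ and $b$ to two marks of a fixed sphere with four marks. The other two marks of that sphere become the new $a$ and $b$. As $\cU_{0,4}$ is connected, we can deform the sphere so that these two marks arise by splitting a single mark. This gives the factorisation up to homotopy.

\emph{Step 3: $\phi$ is bijective for $n=0$.} Ordered tuples of disjoint marks on $U_g$ form a semi-simplicial space with contractible realisation. Indeed, we may replace marks by framed points, any finitely many of which are disjoint from a further one, and apply \cite[Theorem 6.2]{GRW}. So $\cU_{g,0}\simeq|\cU_{g,\bt+1}|$. By Step 2 all face maps are isomorphisms on $H_{\le i}$. The semi-simplicial indexing category is contractible, so the corresponding rows of the spectral sequence are those of a constant diagram. Therefore $H_i(\cU_{g,1})\cong H_i(\cU_{g,0})$.

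\emph{Step 4: $\gamma$ is injective.} Since $\gamma$ commutes with $\phi$, we may assume $n\ge1$. Attaching a sphere with six marks gives a map $\cU_{g-2,n}\to\cU_{g-2,n+4}$, which is an isomorphism on $H_i$ by Step 2. Its composites with $d_0$ and $d_1$ both attach a point of $\cU_{1,4}$, so they are homotopic. Thus $d_0=d_1$ in \eqref{eq:coeq}.
\end{proof}

\section{Spaces of surgeries}\label{sec:surgery}

Let $\cK$ be the category of finite sets in which a morphism $T\to T'$ is an injection $T'\hookrightarrow T$, together with a choice of ``forget'' or ``glue'' for each element outside its image. We write $\phi_t$ and $\gamma_t$ for the two morphisms $T\to T\setminus\{t\}$. For a $\cK$-diagram $\cF$ put $\|\cF\|=\hocolim_\cK\cF$. This space maps to $B\cK$.

We will use the following observation three times. If $\theta\colon\cF(T)\to\cF(T\sqcup\{*\})$ is natural in $T$, then
\begin{equation}\label{eq:trick}
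\phi_*\theta\ \text{ and }\ \gamma_*\theta\ \text{ induce homotopic self-maps of }\|\cF\|,
\end{equation}
because both are homotopic to the map induced by $\theta$.

Consider the $\cK$-diagram
\[\cW(T)=\cU\bigl(\{0\}\sqcup(T\times\{\pm\})\bigr).\]
Let $\cW^c\subset\cW$ be the subdiagram of connected manifolds. Let $\cW^s\subset\cW$ be the subdiagram of disjoint unions of 3-spheres whose dual graph is a forest. Equivalently, $x\in\cW^s(T)$ if the manifold $\bar x$ obtained by gluing all pairs in $T$ is a union of 3-spheres. Put
\[F=\mathrm{hofib}_\emptyset\bigl(\|\cW\|\to B\cK\bigr).\]
There is a canonical map $\cW(\emptyset)\to F$. We will compute $F$ in two ways, using $\cW^c$ and $\cW^s$.

\begin{prop}\label{prop:surgery}
The inclusions $\|\cW^c\|\to\|\cW\|\leftarrow\|\cW^s\|$ are equivalences.
\end{prop}
\begin{proof}
Let $\mathsf W$ be the Grothendieck construction of $\cW$. Its objects are pairs $(T,x)$, and a morphism is a morphism of $\cK$ together with an isomorphism from the resulting marked manifold to the target. We form it in each simplicial degree, so that its classifying space is $\|\cW\|$ by Thomason's theorem \cite{Thomason}. Let $\mathsf V\subset\mathsf W$ correspond to $\cW^c$ or to $\cW^s$. In each case we define a poset $\Pi(x)$, and for $\Lambda\in\Pi(x)$ an object $x[\Lambda]\in\cW(T\sqcup\Lambda)$.
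\begin{itemize}
\item For $\cW^c$, let $\Pi(x)=\Con(x,C)$, with $C$ the marks of $x$. Let $x[\Lambda]$ be $x$ with the additional marks. To \emph{undo} an element of $\Lambda$ is to forget it, and to \emph{perform} it is to glue it.
\item For $\cW^s$, let $\Pi(x)=\Sep(\bar x,C)$, with $C$ the mark $0$ and the necks indexed by $T$. Let $x[\Lambda]$ be $x$ cut along $\Lambda$. To \emph{undo} an element of $\Lambda$ is to glue it, and to \emph{perform} it is to forget it.
\end{itemize}
In both cases elements of $\Pi(x)$ lie in the complement of the marks of $x$, and a morphism $x\to y$ induces an inclusion $\Pi(x)\to\Pi(y)$. For $\cW^s$ this uses (S1). Undoing all of $\Lambda$ recovers $x$. If $\Lambda\subseteq\Lambda'$ in $\Pi(x)$, then performing $\Lambda$ in $x[\Lambda']$ gives an object of $\mathsf V$. If $x\in\mathsf V$, then $x[\Lambda']\in\mathsf V$.

Let $\widetilde{\mathsf W}$ have as objects the tuples $(T,x,\Lambda\subseteq\Lambda')$ with $\Lambda,\Lambda'\in\Pi(x)$. A morphism to $(S,y,\Xi\subseteq\Xi')$ is a morphism of $\mathsf W$ under which $\Lambda\subseteq\Xi\subseteq\Xi'\subseteq\Lambda'$. This is the Grothendieck construction of the twisted arrow posets of the $\Pi(x)$, whose realisations are contractible by Proposition~\ref{prop:contractible}. So the projection $p\colon\widetilde{\mathsf W}\to\mathsf W$ induces an equivalence, and so does its restriction over $\mathsf V$.

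Define $m\colon\widetilde{\mathsf W}\to\mathsf W$ on objects by $x[\Lambda']$, and on morphisms by undoing $\Lambda'\setminus\Xi'$. Define $q\colon\widetilde{\mathsf W}\to\mathsf V$ on objects by performing $\Lambda$ in $x[\Lambda']$, and on morphisms by undoing $\Lambda'\setminus\Xi'$ and performing $\Xi\setminus\Lambda$. Undoing $\Lambda'$ and performing $\Lambda$ give natural transformations $p\leftarrow m\to q$. Over $\mathsf V$ all three functors take values in $\mathsf V$. Hence $q\circ p^{-1}$ is a homotopy inverse to the inclusion.
\end{proof}

\begin{prop}\label{prop:connected}
For every $i$ and all sufficiently large $g$, the map from $\cU_{g,1}\subset\cW(\emptyset)$ to the component of $F$ containing its image is an isomorphism on $H_{\le i}(-;\Z)$. The space $\|\cW\|$ is connected.
\end{prop}
\begin{proof}
Define $\theta\colon\cW^c(T)\to\cW^c(T\sqcup\{*\})$ by attaching a sphere with four marks at the mark $0$, and calling the three free marks $0$ and $(*,\pm)$. Then $\phi_*\theta$ is an objectwise equivalence, and $\sigma=\gamma_*\theta$ raises the genus by one. By \eqref{eq:trick}, $\sigma$ is an equivalence on $\|\cW^c\|$. So if $\cW^c_\infty$ is the objectwise telescope of $\sigma$, then $\|\cW^c\|\to\|\cW^c_\infty\|$ is an equivalence over $B\cK$.

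We have $\cW^c_\infty(T)\simeq\Z\times\hocolim_g\cU_{g,1+2|T|}$. By Proposition~\ref{prop:stab}, every morphism of $\cK$ acts on this diagram by an integral homology equivalence. For such a diagram, each value maps by a homology equivalence to the homotopy fibre of the projection from the homotopy colimit to $B\cK$ (\cite{McDuffSegal}, \cite[Theorem 3.2]{Tillmann}). Thus $\cW^c_\infty(\emptyset)\to F$ is a homology equivalence. The first claim follows because $\sigma\simeq\gamma\beta\beta$ is a homology isomorphism in a range tending to infinity.

For the second claim, every object of $\cK$ maps to $\emptyset$, and $\cU_{g,3}$ connects $\cU_{g,1}$ to $\cU_{g+1,1}$ in $\|\cW^c\|$.
\end{proof}

We now turn to $\cW^s$. Let $\cW^m(T)$ be the moduli space of disjoint unions of M\"obius balls, marked by $\{0\}\sqcup(T\times\{\pm\})$, whose dual graph is a forest. By Lemmas~\ref{lem:blocks} and~\ref{lem:absorb} this is a $\cK$-diagram, and $\partial_+\colon\cW^m\to\cW^s$ is an equivalence.

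Let $\cX^0(T)$ be the space of isomorphism classes of such objects in which every ball carries a mark. These objects have no automorphisms, since a M\"obius map is determined by its restriction to a mark. We make $\cX^0$ a strict functor from $\cK$ to topological spaces by discarding unmarked balls whenever they appear. Define $\cX$ in the same way, but without the mark $0$.

\begin{prop}\label{prop:forest}
The maps $\|\cX\|\to B\cK$ and $\|\cX^0\|\to B\cK$ are equivalences.
\end{prop}
\begin{proof}
The forests in which every tree is a single edge form a subfunctor of $\cX$, each value of which is a point. This gives a section $B\cK\to\|\cX\|$. Both spaces are connected $H$-spaces under disjoint union, so it suffices to show that the section is a homology equivalence.

Replace $\cX(T)$ by the product $\cX'(T)$ of $\cX(T)$ with the contractible space of injections $T\to\R^\infty$. We think of the injection as giving each edge a label. The symmetric groups now act freely. For a diagram of simplicial sets $\cF$ with this property, $\|\cF\|$ is the cubical realisation, obtained from $\coprod_n|\cF(\underline n)|\times_{\Sigma_n}[0,1]^n$ by attaching the two faces in direction $t$ along $\phi_t$ and $\gamma_t$. (The cubical realisation preserves equivalences of such diagrams, by the filtration by $n$, and it takes representable functors to contractible cubes.) So $H_*\|\cX\|$ is computed by the total complex of
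\[\bigoplus_{n\ge0}C_*(\cX'(\underline n))\otimes_{\Sigma_n}\mathrm{sgn},\qquad d=\sum_t(-1)^t(\gamma_t-\phi_t).\]
Let $R$ be its quotient by the subcomplex of forests in which every tree is a single edge. We must show that $R$ is acyclic.

Call an edge \emph{outer} if it has a univalent endpoint, and \emph{inner} otherwise. If $t$ is outer, then $\gamma_t=\phi_t$ exactly. Indeed, by Lemma~\ref{lem:absorb}, gluing on a ball with no other marks has the same effect as forgetting the pair and discarding that ball. If $t$ is inner, then $\phi_t$ increases the number of trees by one, whereas $\gamma_t$ preserves the number of trees and the set of outer edges.

Filter $R$ by the number of trees. The filtration is finite in each total degree, since there are at most $n$ trees. On the associated graded complex, $d$ only glues inner edges. That complex therefore splits as $\bigoplus_\ell R_\ell\otimes_{\Sigma_\ell}\mathrm{sgn}$, where $R_\ell$ is the analogous complex of forests with exactly $\ell$ outer edges and a chosen ordering of these edges. Each $R_\ell$ is a bounded below complex of free $\Z[\Sigma_\ell]$-modules, so it is enough to show that $R_\ell$ is acyclic.

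Fix a dilation $\delta$ with $\delta(J)\subset\{x_4>\frac12\}$. The ball $D^4$ then has two disjoint marks, $e_1=\mathrm{id}|_J$ and $e_2=\rho\delta|_J$. Given a forest contributing to $R_\ell$, let $t$ be the first outer edge that is not an entire tree. Let $e_a$ be its mark at the endpoint that is not univalent. Define a new forest as follows. Add a copy of the twice-marked ball, make $(e_a,e_1)$ a new inner edge, and let $e_2$ take the place of $e_a$ in $t$. Shift the old labels by $z\mapsto(0,z)$, and give the new edge the label $(1,0,0,\dots)$.

This construction is continuous, and commutes with gluing any of the old inner edges. Gluing the new edge returns the original forest, with $e_a$ replaced by $e_a\delta$ and with shifted labels. Call this last operation $\kappa$. Placing the new edge first in the sign convention, we obtain a chain null-homotopy of $\kappa\colon R_\ell\to R_\ell$. On the other hand, $\kappa$ is a homotopy equivalence on each space of forests, by means of the dilations $\delta_u$. It is thus a quasi-isomorphism, by the filtration by $n$. Hence $R_\ell$ is acyclic, which proves the claim for $\cX$.

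Let $\iota\colon\cX\to\cX^0$ add a ball carrying only the mark $0$, and let $\pi\colon\cX^0\to\cX$ forget the mark $0$. Then $\pi\iota=\mathrm{id}$. Define $\theta\colon\cX^0(T)\to\cX^0(T\sqcup\{*\})$ by renaming $0$ as $(*,+)$ and adding the twice-marked ball, with marks $(*,-)$ and $0$. We have $\phi_*\theta=\iota\pi$, while $\gamma_*\theta$ shrinks the mark $0$ and is an objectwise equivalence. By \eqref{eq:trick}, $\iota$ induces an equivalence $\|\cX\|\to\|\cX^0\|$ over $B\cK$.
\end{proof}

Let $\cP=\coprod_{r\ge0}\cP_r$ be the moduli space of disjoint unions of unmarked M\"obius balls, where $r$ counts the balls. It is a monoid under disjoint union, and $\cP_r\simeq E\Sigma_r\times_{\Sigma_r}\BSO(4)^r$. The Barratt--Priddy--Quillen--Segal theorem says that the standard map $\cP\to Q(\BSO(4)_+)$ is a group completion \cite{Segal}. It is also a homology isomorphism from $\cP_r$ to the $r$th component in a range of degrees tending to infinity with $r$ \cite{McDuff}.

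\begin{prop}\label{prop:spheres}
There is an equivalence $F\simeq\Omega B\cP\simeq Q(\BSO(4)_+)$ under which $\cP\simeq\cW^m(\emptyset)\to F$ is the group completion map.
\end{prop}
\begin{proof}
The monoid $\cP$ acts on the diagram $\cW^m$ by disjoint union, and $\cW^m(T)\simeq\cP\times\cX^0(T)$. Discarding unmarked balls is therefore a natural equivalence $\cW^m(T)\hq\cP\simeq\cX^0(T)$. By Proposition~\ref{prop:forest}, $\|\cW^m\|\hq\cP\to B\cK$ is an equivalence. Proposition~\ref{prop:surgery} lets us compute $F$ from $\cW^m$, so $\cP$ acts on $F$ and $F\hq\cP\simeq*$.

This action is by equivalences. To see this, define $\theta$ by attaching at $0$ a M\"obius ball with three marks, whose free marks are called $0$ and $(*,+)$, and adding a disjoint ball with the single mark $(*,-)$. Then $\gamma_*\theta$ is an objectwise equivalence, and $\phi_*\theta$ is its composite with adding an unmarked ball. By \eqref{eq:trick}, adding a ball is an equivalence on $\|\cW^m\|$, and hence on $F$.

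It follows that $F\to F\hq\cP\to B\cP$ is a homotopy fibre sequence with contractible total space. So $F\simeq\Omega B\cP$, and the orbit map $\cP\to F$ is the group completion.
\end{proof}

\section{Proof of Hatcher's conjecture}\label{sec:hatcher}

Propositions~\ref{prop:connected} and~\ref{prop:spheres} determine the stable homology. To identify the isomorphism with $\tau\circ s$, we extend the transfer over the category $\cK$. In this section $\cH$ refers to oriented 4-manifolds with $\partial_+X=\partial X$.

\begin{lem}\label{lem:transfer}
There is a $\cK$-diagram $\cQ$ in which all maps are equivalences and $\cQ(\emptyset)\simeq Q(\BSO(4)_+)$, together with a natural transformation $\cH(T\times\{\pm\})\to\cQ(T)$ which is $\tau$ when $T=\emptyset$.
\end{lem}
\begin{proof}
Let $V\subset\R^N$ be a compact oriented 4-manifold. Suppose that the nearest-point retraction $\nu$ onto $V$ is defined and continuous on the closed $\varepsilon$-neighbourhood of $V$. Define
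\[f_V\colon S^N\to S^N\wedge\BSO(4)_+,\qquad y\mapsto\Bigl(\frac{y-\nu(y)}{\varepsilon},\ T_{\nu(y)}V\Bigr).\]
Here the target sphere is $\R^N/\{|y|\ge1\}$, and points outside the neighbourhood go to the base point. Applied in families, this is Dold's description \cite{Dold} of the transfer, so it represents $\tau$.

For some large $N_0$, fix embeddings of $J\sqcup J$ and of $A$ in $3D^{N_0}$, with images $V_\phi$ and $V_\gamma$. Choose them so that they meet the boundary sphere transversely, exactly in their flat faces, and agree outside $D^{N_0}$ under the identification of collars used in gluing. Fix $\varepsilon_0\in(0,1)$ small enough that the above formula defines maps $f_\phi,f_\gamma$ on $2D^N$ for $\varepsilon<\varepsilon_0$ and $N\ge N_0$. These two maps agree on the boundary of $2D^N$.

Consider pairs $(z,\varepsilon)$, where $0<\varepsilon<\varepsilon_0$ and $z\colon T\to\R^N$ is such that the balls $z_t+3D^N$ are disjoint. Let $\cH_N(T)$ be the space of triples $(z,\varepsilon,V)$, where $V\subset\R^N$ meets each of these balls in $z_t+V_\phi$. We require $\varepsilon$ to be admissible for $V$ and for all manifolds obtained from it by replacing copies of $V_\phi$ by $V_\gamma$. Let $\cQ_N(T)$ be the space of triples $(z,\varepsilon,f)$, where $f\colon S^N\to S^N\wedge\BSO(4)_+$ is a based map which equals the translate of $f_\phi$ on each $z_t+2D^N$.

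Both are functors on $\cK$. The morphism $\phi_t$ forgets $z_t$, and $\gamma_t$ does so after replacing $V_\phi$ by $V_\gamma$, or $f_\phi$ by $f_\gamma$, in the $t$th ball. The map $V\mapsto f_V$ is natural. It also commutes with increasing $N$, if $f$ is suspended to $(y,u)\mapsto(f(y),u/\varepsilon)$. Let $\cH_\infty$ and $\cQ$ be the homotopy colimits over $N$.

A point of $\cH_\infty(T)$ determines a marked manifold, compatibly with forgetting and gluing. The resulting map $\cH_\infty(T)\to\cH(T\times\{\pm\})$ is an equivalence, because spaces of embeddings into $\R^\infty$ and the choices of $\varepsilon$ are contractible. Finally, prescribing a map on finitely many discs is a highly connected condition when its target is the $(N-1)$-connected space $S^N\wedge\BSO(4)_+$. The space of choices of $z$ is highly connected too. So every morphism $T\to\emptyset$ induces an equivalence $\cQ(T)\to\cQ(\emptyset)\simeq Q(\BSO(4)_+)$. By two-out-of-three, all morphisms induce equivalences.
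\end{proof}

\begin{thm}\label{thm:hatcher}
For each $i$, all sufficiently large $g$, and all $n\ge0$, the map
\[\tau\circ s\colon\cU_{g,n}\longrightarrow Q_{1-g}(\BSO(4)_+)\]
is an isomorphism on integral homology in degrees $\le i$. In particular
\[H_*(\colim_g\BDiff_{D^3}(U_g);\Z)\cong H_*(Q_0(\BSO(4)_+);\Z),\]
and the stable rational cohomology ring is $\bbQ[\,s^*\alpha_c\mid c\ne1\text{ a monomial in }p_1,e\,]$.
\end{thm}
\begin{proof}
Apply the natural section of Theorem~\ref{thm:natural}, forget the mark $0$, and apply Lemma~\ref{lem:transfer}. This gives a map of $\cK$-diagrams $\cW\to\cQ$. All maps in $\cQ$ are equivalences, so the homotopy fibre of $\|\cQ\|\to B\cK$ is $\cQ(\emptyset)$. On homotopy fibres we obtain
\[\bar\tau\colon F\longrightarrow Q(\BSO(4)_+),\]
whose restriction along $\cW(\emptyset)\to F$ is $\tau\circ s$.

By construction, $s$ fills in the family over $\cP\simeq\cW^m(\emptyset)$ with its M\"obius balls. This family is a fixed ball together with a linear disc bundle over the universal finite covering of $\cP$. The transfer of a disc bundle is its zero section. So $\cP\to F\to Q(\BSO(4)_+)$ is the standard map, up to adding a constant.

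Fix $i$ and take $r$ large. By Proposition~\ref{prop:spheres}, $\cP_r$ maps to a component of $F$ by an isomorphism on $H_{\le i}$. We have just seen that it maps to a component of $Q(\BSO(4)_+)$ by such an isomorphism as well. Hence $\bar\tau$ is an isomorphism on $H_{\le i}$ from one component of $F$ to the component containing its image.

The map $\bar\tau$ comes from a map of fibrations over $B\cK$, so it commutes up to homotopy with the monodromy action of $\pi_1B\cK$. This action is transitive on $\pi_0F$, because $\|\cW\|$ is connected. The same conclusion therefore holds for every component of $F$.

Proposition~\ref{prop:connected} now gives the first claim for $n=1$, the component of the target being $\chi(H_g)=1-g$. The case of general $n$ follows from Proposition~\ref{prop:stab}, since $s$ commutes with forgetting marks. That proposition also identifies $H_{\le i}(\cU_{g,1})$ with the homology of the colimit for large $g$.

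The rational cohomology of each component of $Q(\BSO(4)_+)$ is the polynomial ring on the classes corresponding to the monomials $c\ne1$, and $\tau$ pulls these back to the $\alpha_c$. The classes $s^*\alpha_c$ are compatible with stabilisation. Indeed, by naturality of $s$, stabilisation attaches a fixed handlebody to the filling, and this changes the transfer by a constant.
\end{proof}

\end{document}
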